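\documentclass{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\agr}{agr}
\DeclareMathOperator{\dir}{dir}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\KL}{KL}

\title{\textbf{Average-radius list-recovery of random linear codes\\ over every field}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We bound the output list size $L$ of a random linear code over $\F_q$ whose rate is $\eps$ below list-recovery capacity, for input lists of size $\ell$. Our bounds hold in the average-radius sense and give the following.
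\begin{itemize}
\item \textbf{Optimal list size and alphabet size together.} For every field and every radius, $L\le(2\ell)^{O(1/\eps)}$. In particular, for $\ell\ge2$ a code of rate $R$ is list-recoverable from agreement $R+\eps$ with $q$ and $L$ both $\ell^{O(1/\eps)}$.
\item \textbf{Polynomial lists at low rate.} For agreement $\alpha$ and $q\ge 2\ell/\alpha^4$, the list size at $0.99$ times capacity is $\mathrm{poly}(2\ell/\alpha)$.
\item \textbf{Lists of size $O(1/\eps)$ over small fields.} If the agreement is bounded away from $\ell/q$ and $1$, then $L\le q^{O(\log 2\ell)}/\eps$.
\end{itemize}
These follow from one theorem, whose exponent we show is tight up to a constant factor for a wide range of parameters.
\end{abstract}

\section{Introduction}

List-recovery asks how many codewords can lie close to one combinatorial rectangle. Random linear codes are the usual inner codes when a construction needs both linearity and list-recoverability, and such constructions inherit their alphabet size and list size. Rudra and Wootters~\cite{RW18} introduced the average-radius form of the problem, proved quasipolynomial bounds on the list size, and asked for optimal ones.

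\begin{question}\label{q}
Over a given field $\F_q$, what is the output list size of a random linear code whose rate is $\eps$ below capacity?
\end{question}

\subsection{Basic definitions and context}

A \emph{random linear code} of rate $R$ is the image of a uniformly random matrix $\mathbf G\in\F_q^{n\times Rn}$. The \emph{agreement} of a word $c$ with lists $S_1,\dots,S_n\subseteq\F_q$ is the fraction of indices $i$ with $c_i\in S_i$.

\begin{definition}
A code is \emph{$(\alpha,\ell,L)$-average-radius list-recoverable} if, for all lists of size $\ell$, any $L$ distinct codewords have average agreement less than $\alpha$.
\end{definition}

This implies ordinary list-recoverability. The case $\ell=1$ is list-decoding, and $\alpha=1$ is zero-error list-recovery. Put $p=\ell/q$. For $\alpha>p$ the capacity is\footnote{The expression $1-H_{q/\ell}(1-\alpha)-\log_q\ell$ used in~\cite{RW18} is at most $R^*$.}
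\[
R^*=\frac{D(\alpha)}{\log q},\qquad D(a)=a\log\frac ap+(1-a)\log\frac{1-a}{1-p}.
\]
The argument of Zyablov and Pinsker~\cite{ZP81} gives $L\le q^{O(\ell/\eps)}$ at rate $R^*-\eps$.

\paragraph{Large fields and small fields.}
Since~\cite{RW18}, progress has come at two extremes. Brascamp--Lieb inequalities give $L=\ell^{O(1/\eps)}$, but only over fields much larger than capacity requires~\cite{BCDZ26,GG26}. For fixed fields the list size is $O(1/\eps)$, but the constant is exponential in $\ell$~\cite{DMRR25}.

\paragraph{This work.}
We give one argument for all field sizes. It identifies the quantity that governs Question~\ref{q}:
\begin{equation}\label{eq:T}
T=\frac{\alpha\log(q/\ell)}{H(\alpha)+\eps\log q},
\end{equation}
where $H$ is the binary entropy in nats. When $q\ge2\ell/\alpha^4$, we show that $L\le\eps^{-1}(2\ell/\alpha)^{O(T)}$. When $\F_q$ has a subfield of size $\ell$, we show that $L\ge\ell^{T/2-1}$.

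\paragraph{Outline.}
Section~\ref{sec:overview} sketches the method, and Section~\ref{sec:results} states the results. Sections~\ref{sec:prelim}--\ref{sec:main} prove the upper bound, and Section~\ref{sec:lower} proves the lower bound.

\paragraph{Notation.}
Logarithms are natural, and $\log_+z=\log\max\{z,1\}$. We write $A\lesssim B$ or $A=O(B)$ only with absolute constants. For a set $P$ of vectors, $\rank P=\dim\spn P$, while $\dir P$ is the span of $P-P$ and $\dim P=\dim\dir P$. The symbol $\E_P$ denotes an average over $v\in P$.

\section{Overview of approach}\label{sec:overview}

View a row of $\mathbf G$ as a linear functional $x$ on messages. We use only one property of the code: on any small subspace, a typical row is within about $R\log q$ nats per dimension of being uniform. Given a large set of messages with high agreement, we build a likelihood ratio that violates this property.

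The likelihood ratio counts collisions. Suppose that $x$ maps an $a$-fraction of a set $P$ into a list of size $\ell$. Two random points of $P$ then collide under $x$ with probability at least $a^2/\ell$, whereas a uniform functional identifies a given pair with probability $1/q$. So each linearly independent collision is evidence against uniformity. The resulting statistic is a relative of the moments $\sigma_p$ in~\cite{RW18}. Collisions measure R\'enyi divergence, which exceeds $D(\alpha)$ when $\alpha<1$. This surplus is the source of the term $H(\alpha)$ in~\eqref{eq:T}.

The difficulty is that the independent collisions may run out before they span most of $\dir P$. We handle it by partitioning the list into pieces that are increasingly \emph{spread}, in the spirit of~\cite{ALWZ21,KZ24}. Collisions run out early on a piece only if the entropy of $x(v)$ drops on passing to its descendants. These drops telescope to about $\log\ell$, while the pieces have total weight about $\log L$. Hence the loss is of order $\log\ell/\log L$. A comparison of the same two entropies also underlies~\cite{BCDZ26}.

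This bounds lists of small rank. A second likelihood ratio shows that the size of a list grows only linearly with its rank beyond that point, which gives the factor $1/\eps$.

\section{Results and related work}\label{sec:results}

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that the following holds. Let $q$ be a prime power, $1\le\ell<q$, $\ell/q<\alpha\le1$ and $0<\eps<R^*$. Let $L$ be an integer satisfying either
\begin{itemize}
\item[(a)] $L\ge\eps^{-1}(2\ell)^{CT_0}$, where $T_0=\dfrac{\log(eq/\ell)}{(1-\alpha)(\alpha-\ell/q)^2+\eps\log q}$, or
\item[(b)] $L\ge\eps^{-1}(2\ell/\alpha)^{CT}$, provided that $q\ge2\ell/\alpha^4$.
\end{itemize}
If $n\ge8L/\eps$, then a random linear code of rate $R\le R^*-\eps$ is $(\alpha,\ell,L)$-average-radius list-recoverable with probability at least $1-8q^{-\eps n/8}$.
\end{theorem}

\begin{theorem}\label{thm:lower}
Let $\ell$ be a prime power and let $q>\ell$ be a power of $\ell$. Fix $\alpha,\eps$ as above and a positive integer $m<T/2$. With probability $1-o(1)$ as $n\to\infty$, a random linear code of rate $R^*-\eps$ contains $\ell^m$ codewords that each have agreement at least $\alpha$ with the same lists of size $\ell$.
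\end{theorem}

For such fields with $q\ge 2\ell/\alpha^4$ and $\ell\ge1/\alpha$, the logarithm of the list size therefore lies between $(T/2-1)\log\ell$ and $O(T\log\ell)+\log(1/\eps)$.

\subsection{Optimal alphabet size}

Since $T_0\le3/\eps$, the list size $(2\ell)^{O(1/\eps)}$ suffices for every field and every agreement. We also obtain the following.

\begin{corollary}\label{cor:large}
Let $\alpha=R+\eps\le1$ and $q\ge(e\ell/\alpha)^{4\alpha/\eps}$. With high probability, a random linear code of rate $R$ is $(\alpha,\ell,(e\ell/\alpha)^{O(\alpha/\eps)})$-average-radius list-recoverable.
\end{corollary}
\begin{proof}
We have $D(\alpha)\ge\alpha\log q-\alpha\log(e\ell/\alpha)$, so $R^*\ge\alpha-\eps/4$. Apply Theorem~\ref{thm:main}(b) with gap $\eps/2$, for which $T\le2\alpha/\eps$.
\end{proof}

The alphabet size is optimal up to the constant in the exponent. Indeed $D(\alpha)\le\alpha\log(\alpha/p)$, so $R\le R^*$ forces $q\ge(\ell/\alpha)^{\alpha/\eps}$. At constant rate the list size is also optimal, because every linear code needs $L\ge\ell^{\Omega(R/\eps)}$~\cite{LS25}.

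The closest earlier results are those of Brakensiek, Chen, Dhar and Zhang~\cite{BCDZ26} and of Goyal and Guruswami~\cite{GG26}, which reach this list size over larger fields. Corollary~\ref{cor:large} answers the third open question of~\cite{BCDZ26}. The table compares the bounds for constant $R$ and $\ell\ge2$.

\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|}\hline
Source & Alphabet size & List size\\\hline\hline
\cite{ZP81} & $\ell^{O(1/\eps)}$ & $q^{O(\ell/\eps)}$\\\hline
\cite{RW18} & $\ell^{O(1/\eps)}$ & quasipolynomial in $\ell$\\\hline
\cite{LS25} & $\ell^{O(1/\eps)}$ & $(\ell/\eps)^{O(\ell/\eps)}$\\\hline
\cite{BCDZ26} & $\ell^{O(L/\eps)}$ & $\ell^{O(1/\eps)}$\\\hline
\cite{GG26} & $\ell^{O(1/\eps^2)}$ & $\ell^{O(1/\eps)}$\\\hline
This work & $\ell^{O(1/\eps)}$ & $\ell^{O(1/\eps)}$\\\hline
\end{tabular}
\end{center}

\subsection{Low-rate list-recovery}

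\begin{corollary}
Let $q\ge2\ell/\alpha^4$ and $0<\zeta<1$. With high probability, a random linear code of rate $(1-\zeta)R^*$ is $(\alpha,\ell,(2\ell/\alpha)^{O(1/\zeta)})$-average-radius list-recoverable.
\end{corollary}
\begin{proof}
Take $\eps=\zeta R^*$. Since $H(\alpha)+D(\alpha)\ge\alpha\log(1/p)$, we have $T\le1/\zeta$. With $z=\alpha/p\ge2$, we have $D(\alpha)\ge\alpha(\log z-1+1/z)\gtrsim\alpha\log z$. As $\log q=\log z+\log(\ell/\alpha)$, this gives $1/\eps\lesssim\log(2\ell/\alpha)/(\zeta\alpha)$.
\end{proof}

For $q\ge2\ell^2/\alpha^4$ the same estimate gives $R^*=\Theta(\alpha)$. Thus the question of polynomial list sizes in~\cite[Section 3.1]{RW18} has a positive answer over fields of polynomial size. The bound proved there is $q^{O(\log^2(\ell/\alpha))}$, and it needs $q\ge\ell^{\Omega(1/\alpha)}$.

\subsection{Small fields}

\begin{corollary}
Suppose that $\ell/q+\delta\le\alpha\le1-\delta$. With high probability, a random linear code of rate $R^*-\eps$ is $(\alpha,\ell,L)$-average-radius list-recoverable for $L=\eps^{-1}(2\ell)^{O(\log(eq/\ell)/\delta^3)}$.
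\end{corollary}

This is immediate from Theorem~\ref{thm:main}(a). For ordinary list-recovery, Doron, Mosheiff, Resch and Ribeiro~\cite{DMRR25} obtained $O(1/\eps)$ with a constant of roughly $q^{O(\ell\log q)}$; see~\cite{RV25}. Guruswami, Li and Singhal~\cite{GLS26} proved the average-radius statement for $\ell=1$ and asked for its extension to larger $\ell$.

The quasipolynomial constant is necessary. For $q=\ell^2$, $\alpha=1/2$ and $\eps=1/\log q$, Theorem~\ref{thm:lower} gives $L\ge q^{\Omega(\log\ell)}$. So no bound polynomial in $q$ and $1/\eps$ is possible. For ordinary list-decoding, sharper constants than ours are known~\cite{Sil26,YZ26}.

\section{Preliminaries}\label{sec:prelim}

Fix the parameters of Theorem~\ref{thm:main} and put $\omega=\log(e/p)$. Note that
\[
1\le\omega\le3\log q\qquad\text{and}\qquad\log q\le3\omega\log(2\ell).
\]

\subsection{Divergence estimates}

Let
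\[
D_2(a)=\log\Big(\frac{a^2}p+\frac{(1-a)^2}{1-p}\Big),\qquad \chi(a)=\frac{a-p}{1-p}\log\frac1p .
\]
The affine function $\chi$ has slope at most $\omega$. Let $F$ be the greatest convex minorant of the function that equals $0$ on $[0,p]$ and $D_2$ on $[p,1]$.

\begin{lemma}\label{lem:F}
\begin{itemize}
\item[(a)] $F$ is nondecreasing and $2\omega$-Lipschitz. Also $F(a)\le a\log(1/p)$, and $F\le\chi$ on $[p,1]$.
\item[(b)] For $p<b<1$ we have $F(b)-D(b)\ge(1-b)(b-p)^2/16$. If $p\le1/2$, then also $F(b)-D(b)\ge H(b)-4(1-b)$.
\item[(c)] If $g,g',s\ge0$ and $g+g'+s=1$, then
\[
\max\Big\{\log\Big(\frac{g^2}p+\frac{g'^2}{1-p}\Big),\,-\log2\Big\}\ge F(g)-8s.
\]
\end{itemize}
\end{lemma}
\begin{proof}
(a) Put $y=\max\{a-p,0\}/(1-p)$. For $a\ge p$ we have $D_2(a)=\log(1+y^2(1/p-1))\ge y^2\log(1/p)$. So $F$ dominates the convex function $y^2\log(1/p)$ and agrees with it at $a=1$. Hence all slopes of $F$ are at most $2\omega$. The rest follows from convexity.

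(b) For $a\ge p$, let $Y$ equal $a/p$ with probability $a$, and $(1-a)/(1-p)$ otherwise. Then $\E Y\ge1$ and $D_2(a)-D(a)=\E\,\phi(Y/\E Y)$, where $\phi(z)=z-1-\log z\ge0$. Since $\phi(z)\ge(1-z)^2/2$ for $z\le1$, the second value of $Y$ gives $D_2(a)-D(a)\ge(1-a)(a-p)^2/2$.

Let $\tau$ be the tangent to $D$ at $b$. For $a\in[p,1]$,
\[
D_2(a)-\tau(a)\ge\KL(a\|b)+(1-a)(a-p)^2/2 .
\]
The second term is at least $(1-b)(b-p)^2/16$ when $\frac{p+b}2\le a\le\frac{1+b}2$. For smaller $a$ the first term is at least $(b-p)^2/2$, by Pinsker's inequality. For larger $a$ it is at least $(1-b)(1-\log2)/2$. As $\tau$ is increasing, $\tau+(1-b)(b-p)^2/16\le F$ on $[0,1]$, which is the first claim.

Next, for all $a\in[0,1]$,
\begin{equation}\label{eq:line}
\log_+(a^2/p)\ge a\log(1/p)-3(1-a).
\end{equation}
For $a\ge1/2$ this holds because $2\log a\ge-3(1-a)$. For $p^{1/4}\le a\le1/2$ the left side is at least $\frac12\log(1/p)$. In the remaining case, $a\log(1/p)\le4/e\le3(1-a)$. The right side of~\eqref{eq:line} is therefore at most $F(a)$. The second claim follows from $D(b)=b\log\frac1p+(1-b)\log\frac1{1-p}-H(b)$.

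(c) If $s\le1/2$, the logarithm equals $D_2(g/(1-s))+2\log(1-s)\ge F(g)-3s$. Otherwise the maximum is at least $\log_+(g^2/p)-\log2$, which is at least $F(g)-4$ by~\eqref{eq:line} and (a).
\end{proof}

\subsection{Parameters and tests}

Put $\gamma=(\eps\log q)/4$ and $r=D(\alpha)-3\gamma>0$, so that $R\log q\le r-\gamma$. For $a\ge p$, the value $D(a)$ is the supremum over $\lambda\ge0$ of
\[
\psi(a)=\lambda a-\log Z,\qquad Z=1-p+pe^\lambda .
\]
Fix $\lambda>0$ with $\psi(\alpha)=D(\alpha)-\gamma$, and define $\beta<\alpha$ by $\psi(\beta)=D(\alpha)-2\gamma$. Since $\psi(p)\le0$ and $D(\alpha)>4\gamma$,
\begin{equation}\label{eq:beta}
\beta-p\ge(\alpha-p)/2,\qquad D(\beta)\ge\psi(\beta)=r+\gamma .
\end{equation}
Call a number $\Gamma$ a \emph{margin} if $0<\Gamma\le\chi(\beta)-r$. For example, $F(\beta)-r$ is a margin. Every margin satisfies $\Gamma\le\beta\log(1/p)$. In each case of the proof we fix one margin, depending only on the parameters.

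Let $V=\F_q^{Rn}$, and regard the rows $g_1,\dots,g_n$ of $\mathbf G$ as linear functionals on $V$. Let $x=g_i$ for a uniformly random $i$. A \emph{test} on a subspace $W\ne0$ is a nonnegative function on the dual of $W$ whose average is at most $1$.

Below we attach at most four tests to each set $P\subseteq V$, without reference to the code or the lists. Each is either a test on $\spn P$, or a test on $\dir P$ that is unchanged when $P$ is translated.

\begin{lemma}\label{lem:tests}
With probability at least $1-8q^{-\eps n/8}$, every such test $M$ attached to a set of size at most $L$ satisfies
\begin{equation}\label{eq:test}
\E_x\log M(x)\le r\dim W,
\end{equation}
where $W$ is the subspace on which $M$ is a test.
\end{lemma}
\begin{proof}
For a fixed test, $\prod_iM(g_i)$ has expectation at most $1$. So if $\dim W=m$, then~\eqref{eq:test} fails with probability at most $e^{-nrm}$. At most $q^{m(Rn+L)}$ sets of size at most $L$ have rank $m$. The total failure probability is at most $4\sum_{m\ge1}q^{m(L-\eps n/4)}\le8q^{-\eps n/8}$.
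\end{proof}

From now on we assume~\eqref{eq:test}, and the argument is deterministic. Suppose for contradiction that a set $\Lambda_0$ of $L$ messages has average agreement at least $\alpha$ with lists $S_1,\dots,S_n$. Write $(x,S)=(g_i,S_i)$ for uniform $i$, let $\agr(v)=\Pr[x(v)\in S]$, and put
\[
\Lambda=\{v\in\Lambda_0\setminus\{0\}:\agr(v)\ge\beta\}.
\]

\section{Reduction to lists of small rank}\label{sec:reduce}

\begin{proposition}\label{prop:reduce}
Let $\Gamma$ be a margin and $d=14\ell\log q/\Gamma$. Suppose that every subset of $\Lambda$ of rank at most $d$ has at most $K$ elements, where $K$ is a positive integer. Then $L\le4(K\ell+1)/\eps$.
\end{proposition}

The main step is the following.

\begin{claim}\label{cl:linear}
Every subset of $\Lambda$ of rank $m$ has at most $Km$ elements.
\end{claim}
\begin{proof}
Let $\kappa=\lceil6\ell\log q/\Gamma\rceil$, so that $d\ge\kappa+2\omega/\Gamma$. Suppose that the claim fails. Among subsets of $\Lambda$ of rank greater than $\kappa$, choose $P$ to maximize $|P|/(\rank P-\kappa)$. Then $|P|>K$, so $N:=\rank P-\kappa>2\omega/\Gamma>2$. By maximality, a $j$-dimensional subspace contains at most a $\max\{1,j-\kappa\}/N$ fraction of $P$.

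Draw $v_1,v_2,\dots$, each uniformly from the points of $P$ outside the span of the earlier ones. Independently, draw $m_1$ uniformly from $\{0,\kappa+1\}$, draw $m_2\sim\mathrm{Bin}(N-1,1-1/Z)$, and draw a uniform $\ell$-subset $S'$ of $\F_q$. With $m=m_1+m_2$, define the test
\[
M(x)=\E\big[p^{-m}\,\one\{x(v_1),\dots,x(v_m)\in S'\}\big].
\]

Fix $(x,S)$, and let $a$ be the fraction of $P$ that $x$ maps into $S$. Given the past, each of the first $m_1$ draws is mapped into $S$ with probability at least $a-1/N$. For the $i$th later draw, this probability is at least $(aN-i)/(N-i)$. Put $y=aN-1$. Keeping only $S'=S$ and the better value of $m_1$, we get
\[
M(x)\ge\tfrac12q^{-\ell}\exp\Big((\kappa+1)\log_+\frac{a-1/N}p\Big)\,Z^{1-N}\sum_{i=0}^{\max\{0,\lceil y\rceil\}}\binom yi(e^\lambda-1)^i .
\]
The sum is at least $e^{\lambda y}$. This is clear for $y\le0$, and for $y>0$ the Taylor remainder of $(1+z)^y$ after degree $\lceil y\rceil$ is nonpositive for $z\ge0$. Moreover, $Z^{1-N}e^{\lambda y}=e^{N\psi(a)-\psi(1)}$ with $\psi(1)\le\log q$, and $\log_+(z/p)\ge\chi(z)$ for $z\le1$ by concavity. Thus
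\[
\log M(x)\ge(\kappa+1)\chi(a-1/N)+N\psi(a)-3\ell\log q .
\]
Since $\E_xa\ge\beta$, inequality~\eqref{eq:test} gives
\[
r(\kappa+N)\ge(\kappa+1)(r+\Gamma/2)+Nr-3\ell\log q,
\]
contradicting the choice of $\kappa$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reduce}]
We use the greedy-basis argument of~\cite{GLS26}. For a linearly independent set $I\subseteq\Lambda$, consider the test
\[
M(x)=\E_{S'}\prod_{v\in I}Z^{-1}e^{\lambda\one\{x(v)\in S'\}},
\]
with $S'$ as above. Keeping only $S'=S$ in~\eqref{eq:test}, and using $r\le\psi(\beta)$, gives
\[
\sum_{v\in I}\big(\psi(\agr v)-\psi(\beta)\big)\le\ell\log q.
\]
Sort $\Lambda$ by decreasing agreement and choose a basis $I$ greedily. By Claim~\ref{cl:linear}, the $i$th vector of $\Lambda$ comes no earlier than the $\lceil i/K\rceil$th vector of $I$. So the same sum over $\Lambda$ is at most $K\ell\log q$. The zero vector contributes at most $\log q$, and the other vectors of $\Lambda_0\setminus\Lambda$ contribute negatively. Therefore
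\[
L\gamma=L(\psi(\alpha)-\psi(\beta))\le(K\ell+1)\log q.\qedhere
\]
\end{proof}

\section{Spread partitions}\label{sec:spread}

This section concerns an arbitrary set $P_{-1}\subseteq V$ with $\dim P_{-1}\le d$ and $h=\log|P_{-1}|>0$. Put $t_j=2^jh/(8d)$. Let $J\le\log_2(16d)$ be the first index with $t_J>h$.

For $j=0,\dots,J$, partition each piece of level $j-1$ as follows. From the remaining set $Q$, remove a nonempty subset $P$ that maximizes $\log|P|-t_j\dim P$, and repeat. The removed sets are the \emph{pieces} of level $j$. By construction,
\begin{equation}\label{eq:spread}
|A|\le|P|\,e^{t_j(\dim A-\dim P)}\qquad\text{for all nonempty }A\subseteq Q .
\end{equation}
Taking $A$ to be a point gives $t_j\dim P\le\log|P|$. Hence the pieces of level $J$ are single points, and $t_j\le\log q$ whenever $\dim P\ge1$.

For uniform $v\in P_{-1}$, let $P_j$ be the piece of level $j$ containing $v$. Let $Q_j$ be the set from which it was removed, and let $k_j=\dim P_j$.

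We twice use the following observation. Split a set $A$ into an ordered sequence of parts, and let $A_v$ be the union of the part containing $v$ and all later parts. Then
\begin{equation}\label{eq:order}
\E_A\log\frac{|A|}{|A_v|}\le\frac1{|A|}\sum_{i=1}^{|A|}\log\frac{|A|}i\le1 .
\end{equation}

\begin{lemma}\label{lem:weight}
$\sum_{j=0}^Jt_j\,\E k_j\ge7h/8-(J+1)$.
\end{lemma}
\begin{proof}
By~\eqref{eq:spread} with $A=Q_j$, and by~\eqref{eq:order}, we have $\E\log(|P_{j-1}|/|P_j|)\le t_j\E(k_{j-1}-k_j)+1$. Sum over $j$, using $t_{j+1}-t_j=t_j$ and $t_0k_{-1}\le h/8$.
\end{proof}

Now fix a functional $x$. Let $w_i(v)$ be the fraction of $P_i$ on which $x$ takes the value $x(v)$. For $0\le i<J$ put
\[
z_i=\log(w_{i+1}/w_i),\qquad y_i=z_i+e^{-z_i}-1\ge0,\qquad\Delta_j=\sum_{i=j}^{J-1}2^{j-i}y_i .
\]
The quantity $\Delta_j$ is a discounted measure of the entropy that $x(v)$ loses below level $j$.

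\begin{lemma}\label{lem:telescope}
Let $S'\subseteq\F_q$, $B=x^{-1}(S')$ and $a=\Pr[v\in B]$. Then $\E\big[\one_B\sum_j\Delta_j\big]\le2a\log(|S'|/a)$.
\end{lemma}
\begin{proof}
Given $P_{i+1}$, the mean of $\one_Be^{-z_i}$ is at most $|B\cap P_i|/|P_i|$. Hence $\E[\one_By_i]\le\E[\one_Bz_i]$. Also $\sum_j\Delta_j\le2\sum_iy_i$ and $\sum_iz_i=\log(1/w_0)$. Finally, $\E[\one_B\log(1/w_0)]\le a\log(|S'|/a)$ by Jensen's inequality.
\end{proof}

Fix a piece $P$ of level $j<J$, and write $t=t_j$, $k=\dim P$ and $\Delta=\Delta_j$. For a subspace $U\subseteq\dir P\cap\ker x$, define the \emph{saturation} of $v\in P$ by
\[
\sigma(v)=\frac{|P\cap(v+U)|}{|P\cap(v+\ker x)|}\in(0,1].
\]
It is the fraction of the collisions with $v$ that $U$ already accounts for. The next lemma shows that high saturation forces $U$ to be large.

\begin{lemma}\label{lem:sat}
\begin{itemize}
\item[(a)] Let $c=k-\dim U$. For every $B\subseteq P$,
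\[
\E_P[\one_B\sigma]\le\eta_B(c):=\Pr_P[v\in B,\ \Delta>tc/2]+e^{1-tc/4}.
\]
\item[(b)] Let $B=P\cap x^{-1}(S)$ and $a=|B|/|P|>0$. Suppose that $tk\ge32$, that $\E_P[\one_B(1-\sigma)]\le a/8$, and that $\E_P[\one_B\Delta]\le atk/32$. Then
\[
e^{t\dim U}\ge1+\tfrac a4\big(e^{tk/4}-1\big).
\]
\end{itemize}
\end{lemma}
\begin{proof}
Below, sums and products run over $j\le i<J$. Put
\[
n_i=|P_i\cap(v+U)|,\qquad u_i=n_i/|P_i|,\qquad f_i=\dim(U\cap\dir P_i),\qquad\theta_i=\frac t{2t_i}.
\]
Then $\sum\theta_i\le1$, $u_i\le w_i$, $u_J=w_J=1$ and $\sigma=u_j/w_j$. Since the $\theta_i$ decrease and $z_i\le y_i+1$, summation by parts gives
\begin{equation}\label{eq:abel}
\sum\theta_i\log\frac{u_i}{u_{i+1}}\ge\tfrac12\log\sigma-\sum\theta_iz_i\ge\tfrac12\log\sigma-\tfrac12\Delta-1 .
\end{equation}
All differences of points of $P_i\cap(P_{i+1}+U)$ lie in $\dir P_{i+1}+(U\cap\dir P_i)$. Therefore
\begin{equation}\label{eq:dim}
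\dim\big(P_i\cap(P_{i+1}+U)\big)\le k_{i+1}+f_i-f_{i+1}.
\end{equation}

(a) Let $c_i=k_i-f_i$, so that $c_j=c$ and $c_J=0$. Summing over the cosets of $U$ that meet $P_{i+1}$, and applying~\eqref{eq:spread} at level $i$ with~\eqref{eq:dim}, we get
\[
\E\Big[\frac{u_i}{u_{i+1}}\ \Big|\ P_{i+1}\Big]=\frac{|P_i\cap(P_{i+1}+U)|}{|P_i|}\le e^{-t_i(c_i-c_{i+1})}.
\]
By H\"older's inequality,
\[
\E_P\prod\big(e^{t_i(c_i-c_{i+1})}u_i/u_{i+1}\big)^{\theta_i}\le1.
\]
With~\eqref{eq:abel}, this gives $\E_P[\sigma^{1/2}e^{(tc-\Delta)/2}]\le e$. Since $\sigma\le\sigma^{1/2}$, the points with $\Delta\le tc/2$ contribute at most $e^{1-tc/4}$ to $\E_P\sigma$.

(b) Let $n_i'=|Q_{i+1}\cap(v+U)|$, so that $n_{i+1}\le n_i'\le n_i$. This time we apply~\eqref{eq:spread} at level $i+1$:
\[
\E\Big[\frac{n_i'}{n_{i+1}}\ \Big|\ P_{i+1}\Big]=\frac{|Q_{i+1}\cap(P_{i+1}+U)|}{|P_{i+1}|}\le e^{2t_i(f_i-f_{i+1})}.
\]
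Put $X=\prod(n_i'/n_{i+1})^{\theta_i}\ge1$. As $\sum2\theta_it_i(f_i-f_{i+1})=t\dim U$, H\"older's inequality gives $\E_PX\le e^{t\dim U}$.

We now bound $X$ from below on much of $B$. Let $Y=\sum\theta_i\log(n_i/n_i')\ge0$. By~\eqref{eq:spread}, $|P_i|/|P_{i+1}|\ge e^{t_i(k_i-k_{i+1})}$. So~\eqref{eq:abel} gives
\[
\log X\ge\tfrac12tk+\tfrac12\log\sigma-\tfrac12\Delta-1-Y.
\]
The set $B\cap P_i$ is a union of sets $P_i\cap(v+U)$. Applying~\eqref{eq:order} to each of them gives $\E_P[\one_BY]\le a$. By Markov's inequality, each of the events $\sigma<1/2$, $\Delta>tk/8$ and $Y>4$ holds on at most a quarter of $B$. On the rest of $B$ we have $\log X\ge tk/4$. Since $X\ge1$ everywhere, (b) follows.
\end{proof}

\section{Average-radius list-recovery}\label{sec:main}

For a set $P$ with $k=\dim P\ge1$, draw independent uniform points $v_1,v_1',v_2,v_2',\dots$ of $P$. For $0\le m\le k$ let
\[
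M_m(x)=q^m\Pr\big[v_1-v_1',\dots,v_m-v_m'\text{ are linearly independent and lie in }\ker x\big].
\]
Each $M_m$ is a test on $\dir P$, and so are
\[
M^{\mathrm{I}}=\sum_{m=0}^k2^{m-k-1}M_m,\qquad M^{\mathrm{II}}=1-\beta+\beta\sum_{m=1}^k2^{-m}M_m .
\]
These are the last two tests that we attach to $P$.

Fix $(x,S)$, and let $B=P\cap x^{-1}(S)$ and $a=|B|/|P|$. Suppose that the differences drawn so far span $U\subseteq\ker x$. Put
\[
g=\E_P[\one_B(1-\sigma)],\qquad g'=\E_P[\one_{P\setminus B}(1-\sigma)].
\]
For $\xi\in\F_q$, let $\nu(\xi)=\Pr_P[x(v)=\xi]$ and $\nu'(\xi)=\E_P[\one\{x(v)=\xi\}(1-\sigma)]\le\nu(\xi)$. The next difference lies in $\ker x\setminus U$ with probability $\pi(U)=\sum_\xi\nu(\xi)\nu'(\xi)\ge\sum_\xi\nu'(\xi)^2$. By Cauchy--Schwarz on $S$ and on its complement,
\begin{equation}\label{eq:new}
q\,\pi(U)\ge\frac{g^2}p+\frac{g'^2}{1-p}.
\end{equation}

\subsection{All agreements}

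\begin{proposition}\label{prop:all}
Let $\Gamma=F(\beta)-r$ and $d=14\ell\log q/\Gamma$. Every subset of $\Lambda$ of rank at most $d$ has size at most $(2\ell)^{O(\omega/\Gamma)}$.
\end{proposition}
\begin{proof}
Suppose that such a subset $P_{-1}$ has $h=\log|P_{-1}|\ge C_1\omega\log(2\ell)/\Gamma$, where $C_1$ is a large constant. Then $h\ge C_1\log(2\ell)$ and $d\le\ell h$. Partition $P_{-1}$ as in Section~\ref{sec:spread}. We have $t_0\ge1/(8\ell)$ and $J\le\log_2(16\ell h)$, so Lemma~\ref{lem:weight} gives
\[
\Omega:=\sum_jt_j\E k_j\ge h/2 .
\]

Fix a piece $P$ with $k\ge1$, and fix $(x,S)$. For $1\le c\le k$, let $\mu_c$ be the minimum of $\log(q\pi(U))$ over subspaces $U\subseteq\dir P\cap\ker x$ of codimension at least $c$ in $\dir P$. Then $\mu_c$ is nondecreasing in $c$, and $\log M_m(x)\ge\mu_k+\dots+\mu_{k-m+1}$. Taking $m$ to be the number of $c$ with $\mu_c\ge-\log2$ gives
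\[
\log M^{\mathrm I}(x)\ge\sum_{c=1}^k\max\{\mu_c,-\log2\}-\log2 .
\]
For $U$ of codimension at least $c$, Lemma~\ref{lem:sat}(a) gives $a-g\le\eta_B(c)$ and $1-g-g'\le\eta_P(c)$. By~\eqref{eq:new} and Lemma~\ref{lem:F},
\[
\max\{\mu_c,-\log2\}\ge F(a)-2\omega\,\eta_B(c)-8\,\eta_P(c).
\]
For any $B'\subseteq P$ we have $t\sum_{c\ge1}\eta_{B'}(c)\le2\E_P[\one_{B'}\Delta]+\rho(t)$, where $\rho(t)=et/(e^{t/4}-1)$. Therefore
\[
t\log M^{\mathrm I}(x)\ge tkF(a)-4\omega\E_P[\one_B\Delta]-16\E_P\Delta-(2\omega+8)\rho(t)-t\log2 .
\]

Average over $(x,S)$, using~\eqref{eq:test} and $\E_xF(a)\ge F(\beta)$. Then sum over all pieces with $k\ge1$, giving $P$ the weight $|P|/|P_{-1}|$. Apply Lemma~\ref{lem:telescope} with $S'=S$ and with $S'=\F_q$. Since only levels with $t_j\le\log q$ occur, we obtain
\[
\Gamma\,\Omega\le8\omega\log(2\ell)+32\log q+(2\omega+8)\sum_j\rho(t_j)+2\log q .
\]
The function $\rho$ is bounded and decays exponentially, so $\sum_j\rho(t_j)\lesssim\log(2\ell)$. Thus $\Gamma h\lesssim\omega\log(2\ell)$, which is a contradiction for large $C_1$.
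\end{proof}

\subsection{Small agreement}

When $\alpha$ is small, we need every error term to be proportional to the agreement. Lemma~\ref{lem:sat}(b) makes this possible.

\begin{proposition}\label{prop:small}
There is an absolute constant $\alpha_0>0$ such that the following holds if $\alpha\le\alpha_0$ and $p\le\alpha^4/2$. The number $\Gamma=\gamma+\frac\beta2\log\frac1\beta$ is a margin, and every subset of $\Lambda$ of rank at most $d=14\ell\log q/\Gamma$ has size at most $(\ell/\beta)^{O(\beta\omega/\Gamma)}$.
\end{proposition}
\begin{proof}
We have $p\le8\beta^4$, so $\log(1/\beta)\le\omega/4+1$. Both $\omega$ and $\log(1/\beta)$ are as large as we wish when $\alpha_0$ is small. From~\eqref{eq:beta} and $D(\beta)\le\beta\log(\beta/p)$,
\begin{equation}\label{eq:r}
r\le\beta\omega-\beta\log(1/\beta)-\gamma .
\end{equation}
Since $\chi(\beta)\ge(\beta-p)\log(1/p)\ge\beta\omega-2\beta$, the number $\Gamma$ is a margin. In particular, $\beta\omega/\Gamma\ge1$.

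Split the subset into at most $\log_2(2/\beta)$ classes, on each of which the agreement lies in an interval $[b,2b]$ with $b\ge\beta$. It suffices to bound one class $P_{-1}$. Suppose that $h=\log|P_{-1}|\ge C_1\beta\omega\log(\ell/\beta)/\Gamma$. Then $h\ge C_1\log(\ell/\beta)$ and $d\le\ell h/\beta$.

Partition $P_{-1}$, and call a piece \emph{large} if $tk\ge64$. By Lemma~\ref{lem:weight}, the large pieces contribute $\Omega'\ge7h/8-65(J+1)\ge h/2$ to $\sum_jt_j\E k_j$.

\begin{claim}\label{cl:piece}
For every large piece $P$ and every $(x,S)$, with $E=\E_P[\one_B\Delta]$,
\[
\log M^{\mathrm{II}}(x)\ge ka(\omega-14)-3\beta k-O\Big(\frac\omega t\big(E+a\one\{t<32\}\big)+a\log\frac1\beta\Big).
\]
\end{claim}
\begin{proof}
We always have $\log M^{\mathrm{II}}\ge-2\beta$. This proves the claim if $a\le\beta/\omega$ or $E>atk/32$, so assume that neither holds.

Let $U\subseteq\dir P\cap\ker x$ have the least dimension $m$ among subspaces with $g\le a/8$. Such a subspace exists, because $g=0$ for $\dir P\cap\ker x$ itself. By~\eqref{eq:new}, if $m\ge1$ then
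\begin{equation}\label{eq:gain}
\log M^{\mathrm{II}}(x)\ge m\log\frac{a^2}{128p}-\log\frac1\beta .
\end{equation}

\emph{Case 1: $a\le1/40$.} Put $s=tk\ge64$. Lemma~\ref{lem:sat}(b) gives $tm\ge\log(1+\frac a4(e^{s/4}-1))$. If $a\ge4e^{-s/8}$, the right side is at least $s/8\ge5as$. Otherwise it is at least
\[
\log\big(1+\tfrac a4(e^{s/8}-1)\big)\ge\tfrac a8(e^{s/8}-1)\ge5as.
\]
So $m\ge5ak$, and in particular $m\ge1$. Using $a>\beta/\omega$ in~\eqref{eq:gain},
\[
\log M^{\mathrm{II}}(x)\ge m\big(\omega-3\log(1/\beta)-2\log\omega-6\big)\ge m\omega/5\ge ka\omega .
\]

\emph{Case 2: $a>1/40$.} Put $c=k-m$. If $tc\ge32$, then Lemma~\ref{lem:sat}(a) gives $7a/8\le2E/(tc)+e^{-7}$, so $c\le4E/(at)\le k/8$. If $tc<32$, then $c\le k/2$, and $c=0$ unless $t<32$. In both cases $m\ge1$ and $c\lesssim(E+a\one\{t<32\})/t$. Now~\eqref{eq:gain} gives
\[
\log M^{\mathrm{II}}(x)\ge(k-c)(\omega-14)-40a\log(1/\beta),
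\]
which proves the claim.
\end{proof}

Multiply Claim~\ref{cl:piece} by $t$, average over $(x,S)$, and sum over large pieces with weights $|P|/|P_{-1}|$. On each piece $\E_xa\in[b,2b]$. The three error terms are bounded as follows.
\begin{itemize}
\item By Lemma~\ref{lem:telescope} and concavity, the quantities $E$ total $O(b\log(\ell/\beta))$.
\item Since $t_0\ge\beta/(8\ell)$, only $O(\log(\ell/\beta))$ levels have $t_j<32$.
\item The last term totals $O(b\log(1/\beta)\log q)=O(b\,\omega\log(\ell/\beta))$.
\end{itemize}
Applying~\eqref{eq:test} and dividing by $b$ gives
\[
\Omega'\,(\omega-17-r/b)\lesssim\omega\log(\ell/\beta).
\]
By~\eqref{eq:r}, the factor in parentheses is at least $\log(1/\beta)-17+\gamma/\beta\ge\Gamma/\beta$. Hence $h\lesssim\beta\omega\log(\ell/\beta)/\Gamma$, which is a contradiction for large $C_1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

For (a), take $\Gamma=F(\beta)-r$. By~\eqref{eq:beta} and Lemma~\ref{lem:F}(b), $\Gamma\ge\gamma+(1-\alpha)(\alpha-p)^2/64$. So $1\le\omega/\Gamma\lesssim T_0$. Propositions~\ref{prop:reduce} and~\ref{prop:all} give $L\le\eps^{-1}(2\ell)^{O(T_0)}$, which is a contradiction when $C$ is large.

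For (b), note that $p\le1/2$, so $\omega\lesssim\log(1/p)$, and that $\alpha/2\le\beta\le\alpha$.

If $\alpha>\alpha_0$, use the same $\Gamma$. Here $\beta-p\ge\alpha_0/4$, so the two bounds of Lemma~\ref{lem:F}(b) combine to give $F(\beta)-D(\beta)\gtrsim H(\beta)\ge H(\alpha)/2$. Thus $\omega/\Gamma\lesssim T$, and we conclude as before.

If $\alpha\le\alpha_0$, use Proposition~\ref{prop:small} in place of Proposition~\ref{prop:all}. Now $H(\alpha)\lesssim\beta\log(1/\beta)$, so $1\le\beta\omega/\Gamma\lesssim T$. Proposition~\ref{prop:reduce} gives $L\le\eps^{-1}(2\ell/\alpha)^{O(T)}$, again a contradiction. \qed

\section{The lower bound}\label{sec:lower}

We prove Theorem~\ref{thm:lower} by adding errors to the subfield construction of~\cite{GLMRSW22}. The second-moment step is that of~\cite{MRRSW20}.

Define a distribution $\tau$ on $\F_q^m$ as follows. With probability $\alpha$, output $cz$ for uniform $c\in\F_q^*$ and $z\in\F_\ell^m$. Otherwise output a uniform vector. For a subspace $W\subseteq\F_q^m$ of dimension $i\ge1$, let $\tau_W$ be the distribution of the inner products of a sample with a basis of $W$.

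\begin{claim}\label{cl:entropy}
$i\log q-H(\tau_W)<iR\log q$, where $H(\tau_W)$ is Shannon entropy.
\end{claim}
\begin{proof}
The image of $z$ is uniform on an $\F_\ell$-subspace $A$ that spans $\F_q^i$ over $\F_q$. For $y\ne0$, put $N_y=|A\cap\F_qy|\le q$. The image of $A$ spans $\F_q^i/\F_qy$, so $|A|\ge N_y\ell^{i-1}$. The image of $cz$ therefore equals $y$ with probability
\[
\frac{N_y-1}{(q-1)|A|}\le\frac{\ell^{1-i}}q.
\]
It equals $0$ with probability at most $\ell^{-i}\le1/2$. So its entropy is at least $i\log\ell+\frac12\log(1/p)$. By concavity of entropy,
\[
i\log q-H(\tau_W)\le\alpha(i-\tfrac12)\log(1/p).
\]
On the other hand, $R\log q\ge\alpha\log(1/p)-H(\alpha)-\eps\log q$. The claim follows from $i\le m<T/2$.
\end{proof}

Choose distributions $\tau_n\to\tau$ with denominator $n$ that give mass at least $\alpha$ to $\bigcup_cc\F_\ell^m$. Let $Y$ count the linearly independent tuples $\mathbf b=(b_1,\dots,b_m)$ of messages for which the rows of $\mathbf{Gb}$ have empirical distribution $\tau_n$. Each tuple is counted with probability $\pi=q^{-mn}e^{nH(\tau)+o(n)}$.

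Tuples whose spans meet only in $0$ are counted independently. Given $\mathbf b$, at most a constant times $q^{Rn(m-i)}$ tuples $\mathbf b'$ have a span meeting that of $\mathbf b$ in dimension $i\ge1$. For such a tuple, conditioning on $\mathbf{Gb}$ fixes $\mathbf{Gb}'$ on an $i$-dimensional subspace $W\subseteq\F_q^m$ and leaves it otherwise uniform. At most $e^{n(H(\tau)-H(\tau_W))+o(n)}$ of its completions have row distribution $\tau_n$. So $\mathbf b'$ is counted with conditional probability at most $\pi q^{in}e^{-nH(\tau_W)+o(n)}$. By Claim~\ref{cl:entropy},
\[
\frac{\E Y^2}{(\E Y)^2}\le1+\sum_{W\ne0}\exp\Big(n\big((1-R)\dim W\cdot\log q-H(\tau_W)\big)+o(n)\Big)=1+o(1).
\]

Thus, with probability $1-o(1)$, some tuple is counted and $\mathbf G$ is injective. The $\ell^m$ combinations of the codewords $\mathbf Gb_j$ with coefficients in $\F_\ell$ are then distinct. In at least $\alpha n$ coordinates they all take values in one set $c\F_\ell$, which we use as the list for that coordinate. \qed

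\section{Conclusion}

We have determined the exponent in the list size of random linear codes, up to a constant factor, in two settings. The first is constant rate over fields of size at least $\ell^{C/\eps}$, with $\ell\ge2$. The second is fields of size at least $2\ell/\alpha^4$ that have a subfield of size $\ell\ge1/\alpha$. Question~\ref{q} remains open in three respects.

First, when $q<2\ell/\alpha^4$ and $\alpha-\ell/q$ tends to zero, only Theorem~\ref{thm:main}(a) applies. Its bound can be exponential in a power of $1/(\alpha-\ell/q)$, and the quasipolynomial bound of~\cite{RW18} can be better there. Second, we have no matching lower bound when $\ell$ is much smaller than $1/\alpha$, and for $\ell=1$ our bound is not tight over large fields. Third, Theorem~\ref{thm:lower} uses a subfield, and the list size over small prime fields may be smaller.

\end{document}
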